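\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[comma,authoryear]{natbib}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathsf E}
\newcommand{\PP}{\mathsf P}
\newcommand{\QQ}{\mathsf Q}
\newcommand{\MM}{\mathsf M}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\oP}{o_{\QQ}(1)}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Scaling limit of random $k$-differentials]{Scaling limit of the flat metric of a random $k$-differential}
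\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\citet{Sau} proposed to view hyperbolic cone surfaces as limits, for $k\to\infty$, of the flat surfaces defined by $k$-differentials. We determine the law of a Masur--Veech random $k$-differential beyond this first order, in every genus and for all prescribed cone angles in $(0,2\pi)$. The logarithm of the ratio between the flat and the hyperbolic metric, multiplied by $\sqrt k$, converges to the massive bilaplacian field with covariance $8\pi(2-\Delta)^{-2}$. We also obtain limit laws for distances and for lengths of closed geodesics, and a Poisson limit for short saddle connections.
\end{abstract}
\maketitle

\section{Introduction}

A $k$-differential on a compact Riemann surface $X$ is a meromorphic section $\eta$ of $K_X^{\otimes k}$. It defines a flat metric $|\eta|^{2/k}$, with cone angle $2\pi(1+j/k)$ at a point where $\eta$ has order $j>-k$. The moduli spaces of such metrics carry a natural finite measure, the Masur--Veech measure; see \citet{Vee} and \citet{Ngu}. We are interested in the shape of a surface drawn from this measure when the genus is fixed and $k$ is large.

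Fix a genus $g\ge0$ and rational numbers $a_1,\dots,a_m\in(0,1)$, where $m\ge0$, such that
\[
\kappa:=2g-2+\sum_{i=1}^m(1-a_i)>0 .
\]
Let $k$ run through the large integers for which all $ka_i$ are integers, and put $n:=\kappa k$. Let $\mathcal P_k$ be the space of pairs $(X,[\eta])$, where $X$ has genus $g$ and marked points $p_1,\dots,p_m$, and $\eta$ is a $k$-differential up to scale, with order $k(a_i-1)$ at $p_i$, no other poles, and $n$ simple zeros $z_1,\dots,z_n$. For $m=0$ this is the principal stratum of holomorphic $k$-differentials.

The surface $X$ also carries a unique conformal metric $\rho=\rho(z)|\mathrm dz|^2$ of curvature $-1$ with angles $2\pi a_i$ at the $p_i$ \citep{McO,Tro}. Its area is $2\pi\kappa$. We scale $\eta$ so that the flat metric has the same area, and define the \emph{conformal factor} $\varphi_\eta$ by
\[
|\eta|^{2/k}=e^{\varphi_\eta}\rho .
\]

\citet{Sau} conjectured that the Weil--Petersson form and its powers are the limits of forms pushed forward from $\mathcal P_k$ to the moduli space of curves. He gives the following reason:
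\begin{quotation}
``Heuristically, the simple zeros form a small punctual negative curvature, and as $k$ goes to infinity, these small singularities equidistribute to approximate a smooth metric of constant negative curvature.''
\end{quotation}
This is a law of large numbers. It leaves open how the singularities are distributed, and what the size and the nature of the error $\varphi_\eta$ are. We answer both questions. The zeros behave like independent points, conditioned by Abel's theorem and reweighted by an explicit quadratic functional of their empirical measure. The error has order exactly $k^{-1/2}$, and its scaling limit solves the linearised Liouville equation driven by white noise.

\medskip
\paragraph{\it Related work.}
The relation between Masur--Veech and Weil--Petersson volumes is surveyed by \citet{CM}. Sauvaget notes that, for $m=0$ and compactly supported test forms, his conjecture follows from \citet{MZ}. The first-order comparison of the flat and Weil--Petersson forms, including convergence in probability on the fibres, is treated in a recent preprint on arbitrary cone angles \citep{WP}, of which we have seen only an excerpt. We do not use it, and we claim no novelty for first-order statements such as Remark~\ref{rem:annealed}. We know of no earlier result on the fluctuations.

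Random flat surfaces have been studied in other regimes. \citet{MRR} prove a Poisson law for saddle connections of translation surfaces of large genus, and \citet{RZ} describe flat spheres with one zero and many poles. Zeros of \emph{Gaussian} holomorphic sections are far more rigid than ours, since the variance of their smooth linear statistics tends to zero \citep{SoT}. Our limit is closer to those of mean-field Coulomb gases \citep{BG,GR}. The Masur--Veech measure, however, is not given by a pair interaction. Its density is a determinant of size $n-g$ whose entries depend on all the zeros, and the main task is to evaluate this determinant up to a factor $1+o(1)$.

\subsection{Main results}
\paragraph{\it Notation.}
Let $\mu$ be the hyperbolic area divided by $2\pi\kappa$, and let $\Delta$ be the Laplacian of $\rho$, with form domain $H^1(X)$. We write $0<\lambda_1\le\lambda_2\le\cdots$ for the non-zero eigenvalues of $-\Delta$, and $e_l$ for real eigenfunctions, orthonormal in $L^2(\mu)$. Sobolev spaces refer to a smooth metric on $X$. Given independent standard Gaussians $\xi_l$, set
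\begin{equation}\label{eq:Xi}
\Xi:=\frac{2}{\sqrt\kappa}\sum_{l\ge1}\frac{\xi_l}{\lambda_l+2}\,e_l .
\end{equation}
This is the centered Gaussian field of zero average whose covariance operator, relative to hyperbolic area, is $8\pi(2-\Delta)^{-2}$.

We denote by $\MM_k^X$ the Masur--Veech probability on $\mathcal P_k$ conditioned on the marked surface $X$. It is defined for every $X$, by Proposition~\ref{prop:dis} below. Positive constants $C,c,\theta$ may depend on $X$ and on the angles, but not on $k$, and may change from line to line.

\begin{theorem}[Scaling limit of the conformal factor]\label{thm:field}
For every $X$ and every $s<1$, the field $\sqrt k\,\varphi_\eta$ converges in law under $\MM_k^X$ to $\Xi$ in $H^s(X)$. Moreover, for every real $\psi=\sum_{l\ge1}\psi_le_l\in L^2(\mu)$,
\[
\frac1{\sqrt n}\sum_{j=1}^n\psi(z_j)\ \Longrightarrow\ \mathcal N\Big(0,\ \sum_{l\ge1}\frac{\lambda_l^2}{(\lambda_l+2)^2}\,\psi_l^2\Big).
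\]
\end{theorem}

The range of $s$ is optimal, because $\varphi_\eta$ has logarithmic singularities and does not belong to $H^1(X)$.

We turn to geometric quantities. By a \emph{class of curves} $\mathcal C$ we mean either all paths between two given points, or a non-trivial free homotopy class of loops in $X$. Let $\ell_\eta(\mathcal C)$ and $\ell(\mathcal C)$ be the infima of the flat and of the hyperbolic length over $\mathcal C$. Let $Q(X)$ be the cotangent space to moduli space, which consists of the quadratic differentials with at most simple poles at the $p_i$. On $Q(X)$ put
\[
G(q,q')=\int_X\frac{q\,\overline{q'}}{\rho},\qquad G_\eta(q,q')=\int_X\frac{q\,\overline{q'}}{|\eta|^{2/k}} .
\]
The first form is the Weil--Petersson cometric \citep{ScT}. We will see that the second is, up to a constant, the cometric induced by the curvature form in Sauvaget's conjecture.

\begin{theorem}[Fluctuations of lengths and of the cometric]\label{thm:lengths}
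The field $\Xi$ has a continuous version. For every $X$, the following limits hold under $\MM_k^X$, jointly with that of $\sqrt k\,\varphi_\eta$ and for finitely many choices of $\mathcal C,q,q'$:
\begin{align}
\sqrt k\,\big(\ell_\eta(\mathcal C)-\ell(\mathcal C)\big)&\Longrightarrow\ \frac12\min_{\gamma}\int_\gamma\Xi\dd\ell,\label{eq:lengths}\\
\sqrt k\,\big(G_\eta(q,q')-G(q,q')\big)&\Longrightarrow\ -\int_X\Xi\,\frac{q\,\overline{q'}}{\rho}.\label{eq:cometric}
\end{align}
The minimum is over the curves in $\mathcal C$ of least hyperbolic length.
\end{theorem}

In particular, for $m=0$ the flat length of the class of a closed hyperbolic geodesic $\gamma$ has Gaussian fluctuations, with limiting variance $2\pi\sum_l(\lambda_l+2)^{-2}\big(\int_\gamma\tilde e_l\dd\ell\big)^2$, where $\tilde e_l=e_l/\sqrt{2\pi\kappa}$.

The last result concerns the smallest scale. A \emph{saddle connection} is a flat geodesic segment which joins two singular points, possibly equal, and has none in its interior. We count them without orientation.

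\begin{theorem}[Short saddle connections]\label{thm:saddle}
For every $X$, the lengths of the saddle connections, multiplied by $k$, converge under $\MM_k^X$ to a Poisson process on $[0,\infty)$ with intensity $\frac\kappa2\,r\dd r$. The convergence is joint with that of $\sqrt k\,\varphi_\eta$, and the two limits are independent. In particular, the probability that all saddle connections are longer than $r/k$ tends to $e^{-\kappa r^2/4}$.
\end{theorem}

\begin{remark}[The unconditioned measure]\label{rem:annealed}
The proof also shows that the law of $X$ under the Masur--Veech probability converges in total variation to the normalised Weil--Petersson measure. Hence the three theorems hold without conditioning, the limiting objects being built on a Weil--Petersson random surface. We do not treat cusps or prescribed angles $\ge2\pi$.
\end{remark}

\paragraph{\it Outline of the article.}
Section~\ref{sec:prel} contains the background and the strategy. Section~\ref{sec:aux} disintegrates the Masur--Veech measure and collects estimates. The law of the zeros is found in Section~\ref{sec:zeros}. Theorems~\ref{thm:field}, \ref{thm:lengths} and \ref{thm:saddle} are proved in Sections~\ref{sec:field}, \ref{sec:lengths} and \ref{sec:saddle}.

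\section{Preliminaries}\label{sec:prel}

We write $dd^c=\frac{\ii}{2\pi}\partial\bar\partial$, and identify the form $\frac{\ii}{2\pi}\sum c_{ij}\,\mathrm dz_i\wedge\mathrm d\bar z_j$ with the Hermitian form $(c_{ij})$. To avoid orbifold points we work over a fundamental domain in Teichm\"uller space.

\subsection{Potential theory on the hyperbolic surface}
Fix a smooth conformal metric $\sigma$ of area one, with distance $|x-y|$ and balls $B(y,r)$, and let $w=\mathrm d\mu/\mathrm d\sigma$. The function $w$ is smooth and positive away from the $p_i$. Near $p_i$ it equals $|z|^{2a_i-2}$ times a positive H\"older function \citep[Section~2]{ScT}. Thus $w\ge c$, and $w\in L^p(\sigma)$ for some $p>1$. Let $2r_y$ be the minimum of $1$, the injectivity radius of $\sigma$, and the distance from $y$ to the marked points. The local form of $w$ gives
\begin{equation}\label{eq:w}
\mu(B(y,r))\le C\min\{w(y)r^2,r^\theta\},\qquad
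\Big|\frac{w(x)}{w(y)}-1\Big|\le C\Big(\frac{|x-y|}{r_y}\Big)^{\theta}\ \text{ if }|x-y|\le r_y .
\end{equation}

Let $\Gamma$ be the symmetric Green's function defined by $dd^c\,\Gamma(\cdot,y)=\delta_y-\mu$ and $\int\Gamma(\cdot,y)\dd\mu=0$. If $\Gamma_\sigma$ is its analogue for $\sigma$, then
\begin{equation}\label{eq:Gsigma}
\Gamma(x,y)=\Gamma_\sigma(x,y)-U(x)-U(y)+\mathrm{const},\qquad U=\int\Gamma_\sigma(\cdot,x)\dd\mu(x)\in W^{2,p}(X).
\end{equation}
Hence $\Gamma(x,y)-2\log|x-y|$ is H\"older on $X\times X$, and $\Gamma$ is bounded above. Together with \eqref{eq:w} this yields, for $s<1$ and uniformly in $x,x'$,
\begin{equation}\label{eq:G}
\int e^{c|\Gamma(x,\cdot)|}\dd\mu\le C,\quad
\|\Gamma(x,\cdot)-\Gamma(x',\cdot)\|_{L^2(\mu)}\le C|x-x'|^\theta,\quad
\|\Gamma(x,\cdot)\|_{H^s}\le C_s .
\end{equation}
Since $dd^c\psi=\frac\kappa2(\Delta\psi)\mu$, we have in $L^2(\mu\otimes\mu)$
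\begin{equation}\label{eq:spec}
-\kappa\,\Gamma(x,y)=\sum_{l\ge1}t_l\,e_l(x)e_l(y),\qquad t_l:=\frac2{\lambda_l}.
\end{equation}
In particular $\sum t_l^2<\infty$, and the $e_l$ are continuous by \eqref{eq:G}.

Comparing the curvatures of the two metrics gives $dd^c\varphi_\eta=\frac1k\sum_j(\delta_{z_j}-\mu)$. Therefore
\begin{equation}\label{eq:u}
\varphi_\eta=u-\log Z,\qquad u:=\frac1k\sum_{j=1}^n\Gamma(\cdot,z_j),\qquad Z:=\int e^u\dd\mu .
\end{equation}
Jensen's inequality shows that $Z\ge1$. We write $\mu_\eta=e^{\varphi_\eta}\mu$ for the normalised flat area.

\subsection{The Masur--Veech measure}\label{sub:MV}
We recall the construction from \citet{Vee}, \citet{BCGGM} and \citet{Ngu}. There is a cyclic cover $\widehat X\to X$ of degree $k$ on which $\eta=\omega^k$ for a holomorphic one-form $\omega$. Let $\mathcal H\subset H^1(\widehat X,\C)$ be the eigenspace of the deck group which contains $[\omega]$. None of the zeros and poles of $\eta$ has order divisible by $k$. In this situation $[\omega]\in\mathcal H$ is a local holomorphic coordinate on the unprojectivised stratum. The flat area is
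\[
A(\eta)=\int_X|\eta|^{2/k}=\langle\omega,\omega\rangle,\qquad
\langle\beta,\beta'\rangle:=\frac{\ii}{2k}\int_{\widehat X}\beta\wedge\overline{\beta'} ,
\]
and this Hermitian form is non-degenerate on $\mathcal H$. The Masur--Veech measure of a subset of $\mathcal P_k$ is the Lebesgue measure of the part of the cone over it where $A\le1$. Put
\[
\alpha:=k\,dd^c\log A .
\]
This is the curvature form considered by \citet{Sau}. The absolute value of its top power is a constant multiple of the Masur--Veech measure, since both are invariant under the unitary group of $\langle\cdot,\cdot\rangle$, which is transitive on positive lines.

By Riemann--Roch, the fibre of $\mathcal P_k$ over $X$ is a Zariski open subset of a projective space of dimension $N:=n-g$.

\subsection{Independent points conditioned by Abel's theorem}
Choose holomorphic one-forms $\varpi_1,\dots,\varpi_g$ with $\frac\ii2\int\varpi_i\wedge\overline{\varpi_j}=\delta_{ij}$. They identify $\Jac X$ with a flat torus, of volume one by the Riemann bilinear relations. Let $J_n:X^n\to\Jac X$ be the Abel--Jacobi map, and give $X^n$ the product of the conformal metrics with area form $\mu$.

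For $\tau\in\Jac X$, let $Y_\tau$ be the set of $n$-tuples of distinct unmarked points with $J_n=\tau$. For large $n$ it is a complex manifold of dimension $N$. We define $\QQ_{n,\tau}$ as the probability proportional to
\begin{equation}\label{eq:Leray}
\frac{\vol_{Y_\tau}}{\det_{\C}(\mathrm dJ_n\,\mathrm dJ_n^*)} .
\end{equation}
By the coarea formula, this is $\mu^{\otimes n}$ conditioned on $J_n=\tau$. For $g=0$ it is just $\mu^{\otimes n}$.

By Abel's theorem there is a $\tau=\tau_k$ for which $Y_\tau$ is the set of ordered zeros of the differentials in the fibre over $X$. We abbreviate $\QQ=\QQ_{n,\tau_k}$ and write $\E$ for its expectation. Measures on the fibre are lifted to $Y_\tau$ by ordering the zeros uniformly at random.

\subsection{Strategy of the proof of Theorem~\ref{thm:field}}
We first separate the fibre from the base.

\begin{proposition}\label{prop:dis}
The restriction of $\alpha$ to the fibre over $X$ is the Hermitian form
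\begin{equation}\label{eq:fibre}
\dot\eta\longmapsto k^{-1}\Var_{\mu_\eta}(\dot\eta/\eta),
\end{equation}
and its $N$-th power is a probability measure $\PP_k^X$. The Masur--Veech measure is a constant multiple of
\[
R(\eta)\,\PP_k^X(\mathrm d\eta)\,\vol_{\mathrm{WP}}(\mathrm dX),\qquad R(\eta):=\frac{\det G}{\det G_\eta}.
\]
Moreover $0<R(\eta)\le R_*(X)$, where $R_*$ does not depend on $k$ and is $\vol_{\mathrm{WP}}$-integrable.
\end{proposition}

Thus $\MM_k^X$ is $R\,\PP_k^X$, normalised. The core of the paper is the following description of the zeros. Set
\[
W_l:=\frac1{\sqrt n}\sum_{j=1}^ne_l(z_j),\qquad
D^{(L)}:=\prod_{l=1}^L(1+t_l)\exp\Big(-\Big(t_l+\frac{t_l^2}2\Big)W_l^2\Big).
\]
As a function of $W_l$, the $l$-th factor is the density of $\mathcal N(0,(1+t_l)^{-2})$ with respect to $\mathcal N(0,1)$.

\begin{proposition}\label{prop:zeros}
For every $X$,
\[
\lim_{L\to\infty}\limsup_{k\to\infty}\ \E\,\Big|\frac{\mathrm d\MM_k^X}{\mathrm d\QQ}-D^{(L)}\Big|=0 .
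\]
\end{proposition}

We will prove only a \emph{lower} bound for the density. As in the lemmas of Scheff\'e and Le Cam \citep{vdV}, this suffices, because the lower bound has asymptotically the full mass one.

Since each $D^{(L)}$ is bounded, Proposition~\ref{prop:zeros} has the following consequence:
\begin{equation}\label{eq:transfer}
\text{tightness and convergence in probability under $\QQ$ imply the same under $\MM_k^X$.}
\end{equation}
Theorem~\ref{thm:field} then reduces to two properties:
\begin{itemize}
\item[(P1)] $\sqrt k\,\varphi_\eta$ is tight in $H^s(X)$;
\item[(P2)] its coordinates in the basis $1,e_1,e_2,\dots$ converge jointly to those of $\Xi$.
\end{itemize}
We obtain (P1) from a second moment bound and Rellich's theorem, as \citet{CHR} do for the potential of independent masses on a torus.

\section{Auxiliary results}\label{sec:aux}

\subsection{Proof of Proposition~\ref{prop:dis}}
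We use the Hodge decomposition $\mathcal H=\mathcal H^{1,0}\oplus\mathcal H^{0,1}$, a standard tool for the area form \citep{Vee}. It is orthogonal, and $\langle\cdot,\cdot\rangle$ is positive on the first summand and negative on the second.

A variation $\dot\eta$ with $X$ fixed changes the periods by those of $\dot\eta\,\omega/(k\eta)$. This form is square integrable, hence holomorphic on $\widehat X$. So these variations span a subspace of $\mathcal H^{1,0}$ of dimension $N+1$. For $q\in Q(X)$ the form $q/\omega$ is square integrable too, because $a_i<1$ and $k\ge2$. Its conjugate lies in $\mathcal H^{0,1}$. Since $\dim\mathcal H=N+1+\dim Q(X)$, the variations with $X$ fixed fill $\mathcal H^{1,0}$, and the forms $\overline{q/\omega}$ fill $\mathcal H^{0,1}$.

The tangent space of $\mathcal P_k$ is $\omega^\perp$, and on it $\alpha=k\langle\cdot,\cdot\rangle/A$. Projecting $\dot\eta\,\omega/(k\eta)$ to $\omega^\perp$ subtracts the $\mu_\eta$-mean of $\dot\eta/\eta$, which gives \eqref{eq:fibre}. The function $k\log A$ is continuous and plurisubharmonic on all non-zero differentials with the allowed poles. It therefore defines a continuous semipositive metric on $\mathcal O(1)$ over $\mathbb P^N$. The Monge--Amp\`ere measure of such a metric has mass one and does not charge proper analytic subsets \citep{BT}. Hence $\PP_k^X$ is a probability.

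Now let $\beta\in\mathcal H$, and let $v$ be its image in the tangent space of Teichm\"uller space. Triangulate the flat surface by saddle connections and deform each triangle affinely. This represents $\beta$ by a closed form with piecewise constant coefficients in flat coordinates, and $v$ by the Beltrami differential $\beta^{0,1}/\omega$. Consequently
\[
q(v)=\int_Xq\,\frac{\beta^{0,1}}{\omega}=-\big\langle\beta,\overline{q/\omega}\big\rangle,\qquad q\in Q(X).
\]
As $-\langle\overline{q/\omega},\overline{q/\omega}\rangle=G_\eta(q,q)$, we get for $\beta\in\mathcal H^{0,1}$
\[
-\langle\beta,\beta\rangle=\sup_{q\ne0}\frac{|q(v)|^2}{G_\eta(q,q)} .
\]
So on the orthogonal complement of the fibre, $\alpha$ is $-k/(2\pi\kappa)$ times the metric dual to $G_\eta$. The volume form of this dual metric is $R\,\vol_{\mathrm{WP}}$. Taking the top power of $\alpha$ gives the disintegration.

Finally, $R$ is the ratio of the volumes of the unit balls of $G_\eta$ and $G$. By Cauchy--Schwarz, $(\int|q|)^2\le2\pi\kappa\,G_\eta(q,q)$. We may therefore take
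\[
R_*(X):=\frac{\vol\{q:(\int|q|)^2\le2\pi\kappa\}}{\vol\{q:G(q,q)\le1\}} .
\]
The norm $\int|q|$ is dual to the Teichm\"uller metric. That metric is comparable to a K\"ahler metric of finite volume on moduli space \citep{McM}, so $R_*\vol_{\mathrm{WP}}$ has finite mass.\qed

\subsection{Estimates for the reference measure}

\begin{lemma}\label{lem:Q}
The following statements hold under $\QQ_{n,\tau}$ for large $n$, uniformly in $\tau$.
\begin{itemize}
\item[(a)] The measure \eqref{eq:Leray} has mass $1+O(e^{-cn})$. If $n-j\ge C$, any $j$ of the points have density $1+O(e^{-c(n-j)})$ with respect to $\mu^{\otimes j}$. Given these points, the others have law $\QQ_{n-j,\tau'}$ for some $\tau'$.
\item[(b)] If $\int\psi\dd\mu=0$, then $\E|\sum_j\psi(z_j)|^2\le Cn\|\psi\|_{L^2(\mu)}^2$. The weak law of large numbers holds for every $\psi\in L^1(\mu)$. The vector $(W_1,\dots,W_L)$ converges in law to a standard Gaussian.
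\item[(c)] $\sup_x\E\exp(\sqrt n\,|u(x)|)\le C$. The same bound holds conditionally on one or two of the points, if their terms are omitted from $u$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) we may assume $g\ge1$. The map $J_g$ is holomorphic and generically $g!$-to-one. The density $\chi_g$ of $(J_g)_*\mu^{\otimes g}$ is the sum of $w^{\otimes g}/|\det\mathrm dJ_g|^2$ over the regular preimages, the Jacobian being taken relative to $\sigma$. Small negative powers of a non-zero holomorphic function are locally integrable, and $w\in L^p$. Changing variables and using H\"older's inequality, we get $\chi_g\in L^{1+\delta}$ for some $\delta>0$.

By the Hausdorff--Young inequality, some power of the Fourier coefficients of $\chi_g$ is summable. The non-trivial coefficients have modulus less than one, because $\chi_g$ is a density. They are the $g$-th powers of those of $(J_1)_*\mu$. It follows that for large $j$ the measure $(J_j)_*\mu^{\otimes j}$ has a continuous density $\chi_j=1+O(e^{-cj})$.

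If $n-j\ge2g-1$, every fibre of the projection of $J_n^{-1}(\tau)$ to $j$ coordinates has dimension $n-j-g$, by Riemann--Roch. So the preimage of a proper analytic subset of $X^j$ has dimension less than $N$ and is negligible. In particular we may ignore coinciding points, marked points, and the set where $\mathrm dJ_g$ is singular at the last $g$ points. Elsewhere $z_1,\dots,z_{n-g}$ are local coordinates, and \eqref{eq:Leray} projects to $\chi_g(\tau-J_{n-g})\,\mu^{\otimes(n-g)}$. Integrating out more variables shows that its mass is $\chi_n(\tau)$, and that the first $j$ points have density $\chi_{n-j}(\tau-J_j)/\chi_n(\tau)$. The same formula gives the conditional law. Symmetry completes the proof of (a).

The second moment bound in (b) follows from (a) with $j=2$, and the law of large numbers follows by truncation. By (a), all but $\lfloor n^{1/4}\rfloor$ of the points are within $o(1)$ of an independent sample in total variation. The remaining ones change $W_l$ by $O(n^{-1/4})$. This gives the Gaussian limit.

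For (c), split the points into two halves and apply Cauchy--Schwarz. By (a), each half may be treated as an independent sample at the cost of a factor $2$. The variables $\Gamma(x,z_j)$ are then centered, with a uniform exponential moment by \eqref{eq:G}. The expectation is thus at most $C(1+C/n)^n$. The conditional version follows from (a).
\end{proof}

\subsection{The derivative of the Green's function}
At each unmarked point $y$, choose measurably a vector $\partial_y$ of type $(1,0)$ such that $\sqrt\pi\,\partial_y$ has unit length for $\mu$. If $\mu$ has Lebesgue density $\mu(z)$ in a chart, one may take $\partial_y=(\pi\mu(z))^{-1/2}\partial/\partial z$. For $(1,0)$-forms $\beta,\beta'$ we then have
\begin{equation}\label{eq:forms}
\int\beta(\partial_y)\overline{\beta'(\partial_y)}\dd\mu(y)=\frac{\ii}{2\pi}\int\beta\wedge\overline{\beta'} .
\end{equation}
Define
\[
f_y(x):=\partial_y\Gamma(x,y),\qquad v_l(y):=\sqrt{t_l/\kappa}\;\partial_ye_l,\qquad h_i(y):=\sqrt\pi\,\varpi_i(\partial_y).
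\]
Note that $\int f_y\dd\mu=0$. Summing $\mu(B(y,r))\le C\min\{w(y)r^2,1\}$ over dyadic radii gives
\begin{equation}\label{eq:Riesz}
\int|x-y|^{-1}\dd\mu(x)\le C\sqrt{w(y)} .
\end{equation}
Hence $\partial_yU$ is bounded, and \eqref{eq:Gsigma} yields, uniformly in $x$ and $y$,
\begin{equation}\label{eq:f}
|f_y(x)|=\frac{1}{\sqrt{\pi w(y)}\,|x-y|}+O(1).
\end{equation}

\begin{lemma}\label{lem:K}
The functions $v_1,v_2,\dots$ and $h_1,\dots,h_g$ together form an orthonormal system in $L^2(\mu)$. The functions $\int|f_y|\dd\mu$ and $\int|f_y||f_{y'}|\dd\mu$ belong to $L^2(\mu)$ and $L^2(\mu\otimes\mu)$ respectively, and
\[
K(y,y'):=\kappa\int f_y\overline{f_{y'}}\dd\mu=\sum_{l\ge1}t_l\,v_l(y)\overline{v_l(y')}\qquad\text{in }L^2(\mu\otimes\mu).
\]
\end{lemma}

\begin{proof}
By Stokes' theorem, $\frac\ii{2\pi}\int\partial e_l\wedge\bar\partial e_{l'}=-\int e_l\,dd^ce_{l'}=\delta_{ll'}\kappa/t_l$ and $\int\partial e_l\wedge\overline{\varpi_i}=0$. With \eqref{eq:forms}, this proves orthonormality.

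From \eqref{eq:f} and $\sqrt w\in L^{2p}(\sigma)$ we obtain
\[
\int|f_y(x)||f_y(x')|\dd\mu(y)\le C+C\int\frac{\mathrm d\sigma(y)}{|x-y||x'-y|}\le C\big(1+\big|\log|x-x'|\big|\big).
\]
The right side belongs to $L^2(\mu\otimes\mu)$, so Fubini's theorem gives both integrability statements. It also follows that the kernel $|f_y(x)|$ defines a bounded operator on $L^2(\mu)$. Hence so does $(F\psi)(y)=\int f_y\psi\dd\mu$, and $K$ is the kernel of $\kappa FF^*$. We have $F1=0$, and \eqref{eq:spec} gives $Fe_l=-\sqrt{t_l/\kappa}\,v_l$. The expansion follows.
\end{proof}

The function $f_y$ is not in $L^2(\mu)$. It becomes square integrable once a cone point of angle $2\pi(1+1/k)$ is placed at $y$. This leads to the measures
\[
\nu_y:=k^{-1}|f_y|^2\,e^{\Gamma(\cdot,y)/k}\,\mu ,
\]
which are close to $\delta_y$.

\begin{lemma}\label{lem:nu}
Uniformly in $y$,
\[
|\nu_y(X)-1|\le\frac{C\log(1/r_y)}k,\qquad\int|x-y|^\theta\dd\nu_y(x)\le\frac Ck .
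\]
Moreover $\int\nu_y(X)\dd\mu(y)=1+O(k^{-2})$.
\end{lemma}

\begin{proof}
By \eqref{eq:Riesz} and \eqref{eq:f}, up to a signed measure of total variation $O(1/k)$,
\[
\nu_y(\mathrm dx)=\big(1+O(1/k)\big)\frac{|x-y|^{2/k-2}}{\pi k\,w(y)}\,\mu(\mathrm dx).
\]
By the first bound in \eqref{eq:w}, the right side gives mass $O(1/k)$ to each dyadic annulus around $y$. This proves the second estimate, and bounds the mass outside $B(y,r_y)$ by $C\log(1/r_y)/k$. By the second bound in \eqref{eq:w}, the mass of $B(y,r_y)$ is
\[
\frac2k\int_0^{r_y}r^{2/k-1}\dd r+O(1/k)=r_y^{2/k}+O(1/k).
\]
The first estimate follows.

For a fixed unmarked $x$, the function $e^{\Gamma(x,\cdot)/k}$ belongs to $W^{2,1}(X)$, so its $dd^c$ integrates to zero. By \eqref{eq:forms} this means that
\[
\frac1k\int|f_y(x)|^2e^{\Gamma(x,y)/k}\dd\mu(y)=\int e^{\Gamma(x,y)/k}\dd\mu(y).
\]
The right side is $1+O(k^{-2})$, by \eqref{eq:G} and because $\Gamma(x,\cdot)$ has mean zero. It remains to integrate in $x$.
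\end{proof}

\section{Proof of Proposition~\ref{prop:zeros}}\label{sec:zeros}

\paragraph{\it Overview of the proof.}
We write $D_k:=\mathrm d\PP_k^X/\mathrm d\QQ$ as a determinant. Three terms contribute to its logarithm at order one: the normalisation $Z$, the diagonal entries, and the off-diagonal entries. We bound each of them from below.

The symbol $\oP$ denotes a variable which tends to zero in $\QQ$-probability as $k\to\infty$. The symbol $\eps_{k,L}$ denotes any variable such that
\[
\lim_{L\to\infty}\limsup_{k\to\infty}\QQ(|\eps_{k,L}|>\delta)=0\qquad\text{for all }\delta>0 .
\]

\subsection{The density as a determinant}
Consider the vectors
\[
V_l:=n^{-1/2}\big(v_l(z_j)\big)_{j\le n},\qquad H_i:=n^{-1/2}\big(h_i(z_j)\big)_{j\le n}
\]
in $\C^n$. By Lemmas~\ref{lem:Q}(b) and \ref{lem:K}, for fixed $L$,
\begin{equation}\label{eq:Gram}
\text{the Gram matrix of $V_1,\dots,V_L,H_1,\dots,H_g$ is $I+\oP$.}
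\end{equation}
Let $\mathcal T$ be the orthogonal complement of $H_1,\dots,H_g$. The vector $\sum_j\bar\zeta_j\,\partial_{z_j}$ is tangent to $Y_\tau$ exactly when $\zeta\in\mathcal T$. The K\"ahler form of $X^n$ corresponds to the Hermitian form $\sum|\zeta_j|^2$.

For a holomorphic family $\eta_t$ on $X$, formula \eqref{eq:u} reads
\[
\log|\eta_t|^2=\sum_j\Gamma(\cdot,z_j(t))+k\log\rho+\mathrm{const}(t).
\]
Applying $\partial/\partial t$ gives $\dot\eta/\eta=\sum_j\bar\zeta_jf_{z_j}+\mathrm{const}$. So the form \eqref{eq:fibre} is the restriction to $\mathcal T$ of $Z^{-1}\zeta^*B\zeta$, where $B$ is $Z/k$ times the covariance matrix of the $f_{z_j}$ under $\mu_\eta$. Explicitly,
\begin{equation}\label{eq:B}
B_{ij}=\frac1k\int f_{z_i}\overline{f_{z_j}}\,e^u\dd\mu-\frac{s_i\overline{s_j}}{kZ},\qquad s_j:=\int f_{z_j}(e^u-1)\dd\mu .
\end{equation}
This matrix is positive semidefinite on all of $\C^n$. Write $B_{\mathcal T}$ for its compression to $\mathcal T$.

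On $Y_\tau$ we have $\alpha^N=N!\,Z^{-N}\det B_{\mathcal T}\,\vol_{Y_\tau}$. The map from $Y_\tau$ to the fibre has degree $n!$. Also, $\det(\mathrm dJ_n\,\mathrm dJ_n^*)$ is $n^g$ times the Gram determinant of $H_1,\dots,H_g$. Since $n^gN!/n!\to1$, Lemma~\ref{lem:Q}(a) and \eqref{eq:Gram} give
\begin{equation}\label{eq:D}
\log D_k=-N\log Z+\log\det B_{\mathcal T}+\oP .
\end{equation}

\subsection{The normalisation}
Since $\int u\dd\mu=0$, we have $Z-1=\int(e^u-1-u)\dd\mu$. By Lemma~\ref{lem:Q}(c),
\begin{equation}\label{eq:Zsmall}
\E[Z-1]\le Cn^{-1},\qquad\E\,\Big|Z-1-\frac12\int u^2\dd\mu\Big|\le Cn^{-3/2}.
\end{equation}
By \eqref{eq:spec},
\begin{equation}\label{eq:uW}
\sqrt n\,u=-\sum_{l\ge1}t_lW_le_l .
\end{equation}
Moreover $\E[W_l^2]\le C$ uniformly in $l$, by Lemma~\ref{lem:Q}(b). Using $N\log Z\le n(Z-1)$, we conclude that
\begin{equation}\label{eq:step1}
-N\log Z\ge-\frac12\sum_{l\le L}t_l^2W_l^2+\eps_{k,L}.
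\end{equation}

\subsection{The diagonal entries}
Put $u_j:=u-\Gamma(\cdot,z_j)/k$ and
\[
b_j:=\frac1k\int|f_{z_j}|^2e^u\dd\mu=\int e^{u_j}\dd\nu_{z_j}.
\]

\begin{lemma}\label{lem:diag}
We have $\max_j|b_j-1|=\oP$ and
\[
\sum_j\log b_j\ge-\sum_{l\le L}t_l(W_l^2-1)+\eps_{k,L}.
\]
\end{lemma}

\begin{proof}
Call $y$ regular if $\log(1/r_y)\le\sqrt k$. By \eqref{eq:w}, all the $z_j$ are regular with probability $1-o(1)$. For regular $y$, Lemma~\ref{lem:nu} gives $\nu_y(X)=1+O(k^{-1/2})$. Conditionally on a regular $z_j$, Lemma~\ref{lem:Q}(c) and Minkowski's inequality bound the fourth moment of $b_j-\nu_{z_j}(X)$ by $Cn^{-2}$. A union bound proves the first claim.

Let $\hat\nu_y=\nu_y/\nu_y(X)$. By Jensen's inequality,
\begin{equation}\label{eq:Jensen}
\sum_j\log b_j\ge\sum_j\log\nu_{z_j}(X)+\sum_j\int\big(u_j-u_j(z_j)\big)\dd\hat\nu_{z_j}+\sum_ju_j(z_j).
\end{equation}

By Lemma~\ref{lem:nu}, the function $y\mapsto\nu_y(X)-1$ has mean $O(k^{-2})$ and $L^2(\mu)$-norm $O(k^{-1})$. So its sum over the $z_j$ is $\oP$, by Lemma~\ref{lem:Q}(b), and so is the sum of its squares. Hence the first sum on the right of \eqref{eq:Jensen} is $\oP$.

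For the second sum, condition on a regular $z_j$. Lemma~\ref{lem:Q}(a),(b) and \eqref{eq:G} give
\[
\E\big[\,|u_j(x)-u_j(z_j)|\ \big|\ z_j\big]\le Cn^{-1/2}|x-z_j|^\theta .
\]
By Lemma~\ref{lem:nu}, the $j$-th term has conditional $L^1$-norm $O(n^{-3/2})$. So this sum is $\oP$ as well.

The third sum is $\frac\kappa n\sum_{i\ne j}\Gamma(z_i,z_j)$. We expand $\Gamma$ by \eqref{eq:spec}. The modes $l\le L$ contribute
\[
-\sum_{l\le L}t_l\Big(W_l^2-\frac1n\sum_je_l(z_j)^2\Big)=-\sum_{l\le L}t_l(W_l^2-1)+\oP .
\]
The remaining kernel has mean zero in each variable. For independent points its contribution would have second moment at most $2\sum_{l>L}t_l^2$. Each term in this second moment involves at most four points, so under $\QQ$ it changes by $O(n^2e^{-cn})$, by Lemma~\ref{lem:Q}(a). This contribution is therefore $\eps_{k,L}$.
\end{proof}

\subsection{The off-diagonal entries}
We approximate a random kernel matrix by a matrix of fixed rank, as in \citet{KG}.

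\begin{lemma}\label{lem:off}
We have
\[
\log\det B_{\mathcal T}\ge\sum_j\log b_j+\sum_{l\le L}\big(\log(1+t_l)-t_l\big)+\eps_{k,L}.
\]
\end{lemma}

\begin{proof}
Let $b=\operatorname{diag}(b_j)$, $S=B-b$ and $S_L=\sum_{l\le L}t_lV_lV_l^*$. We first show that
\begin{equation}\label{eq:S}
\sum_j|S_{jj}|=\oP,\qquad\|S-S_L\|_{\HS}=\eps_{k,L}.
\end{equation}
Condition on $z_i=y$ and $z_j=y'$, where $i\ne j$. By Lemma~\ref{lem:Q}(c), the conditional $L^2$-norm of $e^{u(x)}-1$ is at most
\[
\big|e^{(\Gamma(x,y)+\Gamma(x,y'))/k}-1\big|+Cn^{-1/2}.
\]
This quantity is uniformly bounded and tends to zero for $x\ne y,y'$. Minkowski's inequality, Lemma~\ref{lem:K} and dominated convergence now give
\[
\E\sum_{i\ne j}\Big|\frac1k\int f_{z_i}\overline{f_{z_j}}\,e^u\dd\mu-\frac{K(z_i,z_j)}n\Big|^2
\le\kappa^2\,\E\,\Big|\int f_{z_1}\overline{f_{z_2}}\,(e^u-1)\dd\mu\Big|^2\longrightarrow0 .
\]
The same argument with one point gives $\E|s_1|^2\to0$. Hence the rank-one term in \eqref{eq:B} has trace norm $\oP$, which proves the first part of \eqref{eq:S}.

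Off the diagonal, the expected squared Hilbert--Schmidt distance between $(K(z_i,z_j)/n)$ and $S_L$ is at most $C\sum_{l>L}t_l^2$, by Lemma~\ref{lem:K}. The diagonal entries of $S_L$ are $n^{-1}$ times the values of a non-negative integrable function at the $z_j$. Their maximum is $\oP$ and their sum is tight, so the sum of their squares is $\oP$. This proves \eqref{eq:S}.

Put $S'=b^{-1/2}Sb^{-1/2}$. By Lemma~\ref{lem:diag}, \eqref{eq:S} holds also for $S'$. The regularised determinant $\det_2(I+T)=\det(I+T)e^{-\tr T}$ is Lipschitz on Hilbert--Schmidt balls, with constants independent of the dimension \citep[Theorem~9.2]{Sim}. By \eqref{eq:Gram},
\[
\det\nolimits_2(I+S_L)=\prod_{l\le L}(1+t_l)e^{-t_l}+\oP,\qquad\|S_L\|_{\HS}^2=\sum_{l\le L}t_l^2+\oP .
\]
Uniformly in $L$, the product is bounded away from zero and the sum is bounded. Since $\tr S'=\oP$ and $\det B=\det b\,\det(I+S')$, we obtain
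\[
\log\det B=\sum_j\log b_j+\sum_{l\le L}\big(\log(1+t_l)-t_l\big)+\eps_{k,L}.
\]

It remains to restrict to $\mathcal T$. Fischer's inequality gives $\det B\le\det B_{\mathcal T}\,\det B_{\mathcal T^\perp}$. The space $\mathcal T^\perp$ has dimension $g$, and by \eqref{eq:Gram} the compression of $S_L$ to it is $\oP$. Lemma~\ref{lem:diag} and \eqref{eq:S} then give $\det B_{\mathcal T^\perp}=1+\eps_{k,L}$.
\end{proof}

\subsection{Conclusion}
We insert \eqref{eq:step1} and Lemmas~\ref{lem:diag} and \ref{lem:off} into \eqref{eq:D}. The two sums $\sum_{l\le L}t_l$ cancel, and we are left with
\begin{equation}\label{eq:lower}
\log D_k\ge\log D^{(L)}+\eps_{k,L}.
\end{equation}
The variable $D^{(L)}$ is a bounded continuous function of $W_1,\dots,W_L$. By Lemma~\ref{lem:Q}(b), as $k\to\infty$,
\[
\E\big[D^{(L)}\big]\to1,\qquad\E\big[(D^{(L)})^2\big]\to\prod_{l\le L}\frac{(1+t_l)^2}{\sqrt{2(1+t_l)^2-1}}\le\exp\Big(C\sum_{l\ge1}t_l^2\Big).
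\]
For every $\delta>0$, \eqref{eq:lower} and Cauchy--Schwarz give
\[
\E\big(D^{(L)}-D_k\big)_+\le\delta\,\E\big[D^{(L)}\big]+\E\big[(D^{(L)})^2\big]^{1/2}\,\QQ(|\eps_{k,L}|>\delta)^{1/2}.
\]
So the left side vanishes when $k\to\infty$ and then $L\to\infty$. By Proposition~\ref{prop:dis}, $\E[D_k]=1$. Hence $\E|D_k-D^{(L)}|=2\,\E(D^{(L)}-D_k)_++o(1)$, and
\begin{equation}\label{eq:DP}
\lim_{L\to\infty}\limsup_{k\to\infty}\E\big|D_k-D^{(L)}\big|=0 .
\end{equation}

We now pass from $\PP_k^X$ to $\MM_k^X$. The measure $|q||q'|/\rho$ is finite, and $e^{-\varphi_\eta}=Ze^{-u}$. Lemma~\ref{lem:Q}(c) and \eqref{eq:Zsmall} therefore give
\begin{equation}\label{eq:Glin}
\sqrt k\,\big(G_\eta(q,q')-G(q,q')\big)=-\int\sqrt k\,\varphi_\eta\,\frac{q\,\overline{q'}}\rho+\oP,
\end{equation}
and show that the right side is tight. Thus $R=1+\oP$. As $R\le R_*(X)$, it follows that $\E|R-1|\to0$. Now
\[
\E\big|RD_k-D^{(L)}\big|\le R_*(X)\,\E\big|D_k-D^{(L)}\big|+\|D^{(L)}\|_\infty\,\E|R-1| ,
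\]
so \eqref{eq:DP} holds with $RD_k$ in place of $D_k$. In particular $\int R\dd\PP_k^X\to1$, and Proposition~\ref{prop:zeros} follows.\qed

\medskip
The functions $X\mapsto\int R\dd\PP_k^X$ are dominated by $R_*$. They therefore converge to $1$ in $L^1(\vol_{\mathrm{WP}})$, which proves Remark~\ref{rem:annealed}.

\section{Proof of Theorem~\ref{thm:field}}\label{sec:field}

It suffices to consider $s$ close to $1$. Then $H^s(X)$ embeds continuously in $L^2(\mu)$, by the Sobolev inequality and $w\in L^p$. By \eqref{eq:Zsmall} and \eqref{eq:transfer}, the constant $\sqrt k\log Z$ tends to zero in probability. We may thus replace $\varphi_\eta$ by $u$.

\subsection{Proof of (P2)}
By Lemma~\ref{lem:Q}(b) and Proposition~\ref{prop:zeros}, under $\MM_k^X$ the $W_l$ converge jointly to independent centered Gaussians with standard deviations
\[
\frac1{1+t_l}=\frac{\lambda_l}{\lambda_l+2}.
\]
By \eqref{eq:uW}, the field $\sqrt k\,u$ has zero average and coordinates $-t_lW_l/\sqrt\kappa$. Since $t_l/(1+t_l)=2/(\lambda_l+2)$, these converge in law to the coordinates in \eqref{eq:Xi}.

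For the linear statistic of $\psi$, the modes $l>L$ have second moment at most $C\sum_{l>L}\psi_l^2$ under $\QQ$. By Proposition~\ref{prop:zeros}, they are negligible in $\MM_k^X$-probability when $k\to\infty$ and then $L\to\infty$. This proves the second assertion of the theorem.

\subsection{Tightness: proof of (P1)}
Let $s<s'<1$. By \eqref{eq:G}, the map $y\mapsto\Gamma(\cdot,y)$ is bounded in the Hilbert space $H^{s'}(X)$, and its $\mu$-mean is zero. Applying Lemma~\ref{lem:Q}(b) to each coordinate in an orthonormal basis gives
\[
\E\,\|\sqrt k\,u\|_{H^{s'}}^2\le C .
\]
Balls of $H^{s'}(X)$ are relatively compact in $H^s(X)$. So $\sqrt k\,u$ is tight under $\QQ$, and by \eqref{eq:transfer} also under $\MM_k^X$. The coordinates in (P2) are continuous on $H^s(X)$ and separate its points. Every subsequential limit is therefore $\Xi$.\qed

\section{Proof of Theorem~\ref{thm:lengths}}\label{sec:lengths}

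Near $p_i$ the density of $q\overline{q'}/\rho$ is $O(|z|^{-2a_i})$, which has an integrable power larger than one. Integration against it is thus continuous on $H^s(X)$ for $s$ close to $1$. So \eqref{eq:cometric} follows from \eqref{eq:Glin}, \eqref{eq:transfer} and Theorem~\ref{thm:field}.

For the lengths we need uniform convergence. To obtain it we cut off the logarithmic singularities.

\subsection{Truncation}
Let $\Lambda\ge1$ be a large constant, and put
\[
\Gamma^\flat:=\max\{\Gamma,-\Lambda\log n\},\qquad\varphi^\flat:=\frac1k\sum_j\Gamma^\flat(\cdot,z_j)-\log Z\ \ge\ \varphi_\eta .
\]
The kernels differ only where $|x-y|\le Cn^{-\Lambda/2}$. We fix $\Lambda$ so large that, for large $n$, such points are at hyperbolic distance less than $n^{-10}$, and
\begin{equation}\label{eq:flatsmall}
\sup_x\|\Gamma^\flat(x,\cdot)-\Gamma(x,\cdot)\|_{L^2(\mu)}\le n^{-1}.
\end{equation}

\begin{lemma}\label{lem:unif}
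Under $\MM_k^X$, the pair $(\sqrt k\,\varphi_\eta,\sqrt k\,\varphi^\flat)$ converges in law to $(\Xi,\Xi)$ in $H^s(X)\times C(X)$.
\end{lemma}

\begin{proof}
By \eqref{eq:flatsmall}, the two fields differ by $O(n^{-1/2})$ in $L^2(\mu)$. By Theorem~\ref{thm:field} and \eqref{eq:transfer}, it is enough to show that the second is tight in $C(X)$ under $\QQ$. By \eqref{eq:Zsmall} and \eqref{eq:flatsmall}, we may consider instead
\[
\Phi(x):=\frac1{\sqrt n}\sum_j\Big(\Gamma^\flat(x,z_j)-\int\Gamma^\flat(x,\cdot)\dd\mu\Big).
\]
Let $r=|x-x'|$. The increment $\Gamma^\flat(x,\cdot)-\Gamma^\flat(x',\cdot)$ has $L^2(\mu)$-norm at most $Cr^\theta$, by \eqref{eq:G}. Its supremum norm is at most
\[
C\min\{\log n,\ n^{\Lambda/2}r^\theta\}\le Cn^{1/4}r^{\theta'},\qquad\theta':=\theta/(4\Lambda).
\]
Split the points into two halves as in Lemma~\ref{lem:Q}(c). Rosenthal's inequality gives, for every $p\ge4$,
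\[
\E|\Phi(x)-\Phi(x')|^p\le C_p\big(r^{\theta p}+n^{1-p/4}r^{\theta'p}\big)\le C_p\,r^{\theta'p}.
\]
Also $\E[\Phi(x)^2]\le C$. Kolmogorov's criterion with $p>2/\theta'$ yields tightness.
\end{proof}

Write $\ell_\flat$ for length in the metric $e^{\varphi^\flat}\rho$.

\begin{lemma}\label{lem:surgery}
With $\MM_k^X$-probability $1-o(1)$, every path $\gamma$ is homotopic, with fixed endpoints, to a path $\gamma'$ with
\[
\ell_\flat(\gamma')\le(1+Cn^{-8})\,\ell_\eta(\gamma)+Cn^{-10}.
\]
\end{lemma}

\begin{proof}
Hyperbolic balls of radius $r$ have measure $O(r^2)$. By Lemma~\ref{lem:Q}(a) and \eqref{eq:transfer}, with probability $1-o(1)$ all zeros and marked points are at mutual hyperbolic distance at least $n^{-2}$. By Lemma~\ref{lem:unif} we may also assume $|\varphi^\flat|\le1$.

Around each zero, consider an inner and an outer hyperbolic disc, of radii $n^{-10}$ and $n^{-2}/3$. The outer discs are disjoint and embedded, and $\varphi^\flat=\varphi_\eta$ outside the inner ones. Take a maximal subarc of $\gamma$ which lies in an outer disc and meets the inner disc. Replace its part between the first and the last visit to the inner disc by a hyperbolic segment. This preserves the homotopy class, and the new segment has $\ell_\flat$-length at most $Cn^{-10}$.

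Unless it is all of $\gamma$, such a subarc crosses the annulus between the two discs, and so has flat length at least $cn^{-2}$. There are thus at most $1+Cn^2\ell_\eta(\gamma)$ replacements.
\end{proof}

\subsection{Proof of \eqref{eq:lengths}}
Since $\ell_\eta\le\ell_\flat$, Lemma~\ref{lem:surgery} gives $\ell_\eta(\mathcal C)=\ell_\flat(\mathcal C)+O(n^{-8})$ with probability $1-o(1)$. By Skorokhod's representation theorem, we may assume that the convergence in Lemma~\ref{lem:unif} is almost sure. Then, uniformly over rectifiable curves,
\begin{equation}\label{eq:expand}
\ell_\flat(\gamma)=\big(1+o(k^{-1/2})\big)\,\ell(\gamma)+\frac1{2\sqrt k}\int_\gamma\Xi\dd\ell .
\end{equation}
Applying this to the hyperbolic minimisers gives the upper bound in \eqref{eq:lengths}.

For the lower bound, choose $\gamma_k\in\mathcal C$ with $\ell_\flat(\gamma_k)\le\ell_\flat(\mathcal C)+1/k$, parametrised on $[0,1]$ with constant hyperbolic speed. By \eqref{eq:expand}, $\ell(\gamma_k)\to\ell(\mathcal C)$. By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence which converges uniformly to a hyperbolic minimiser $\gamma\in\mathcal C$ of constant speed. Along it, $\int_{\gamma_k}\Xi\dd\ell\to\int_\gamma\Xi\dd\ell$. Since $\ell(\gamma_k)\ge\ell(\mathcal C)$, the lower bound follows from \eqref{eq:expand}.\qed

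\section{Proof of Theorem~\ref{thm:saddle}}\label{sec:saddle}

\paragraph{\it Close pairs of zeros.}
Let $d$ and $d_\eta$ be the hyperbolic and the flat distance, and put
\[
\Pi_k:=\sum_{i<j}\delta_{k\,d(z_i,z_j)} .
\]
For independent points, the Poisson limit of such a process is classical \citep{SB}. We need it jointly with the $W_l$, and use factorial moments. Two independent points of law $\mu$ are within distance $r/k$ with probability $(1+o(1))\,r^2/(2\kappa k^2)$. Hence $\E[\Pi_k([0,r])]\to\kappa r^2/4$.

Let $I_1,\dots,I_b$ be disjoint bounded intervals, and let $\Psi\ge0$ be a bounded Lipschitz function of $W=(W_1,\dots,W_L)$. A joint factorial moment of the counts $\Pi_k(I_i)$ is a sum over tuples of distinct pairs. View each tuple as a graph. A connected component with $j$ vertices contributes a factor $O(n^jk^{-2(j-1)})$, so only tuples of disjoint pairs survive in the limit. By Lemma~\ref{lem:Q}, the points in such a tuple have density $1+o(1)$ with respect to the product measure. Conditionally on them, $W$ is asymptotically a standard Gaussian, uniformly in their positions. Writing $(x)_j$ for the falling factorial, we obtain
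\[
\E\Big[\Psi(W)\prod_{i=1}^b\big(\Pi_k(I_i)\big)_{j_i}\Big]\longrightarrow
\mathbb E\big[\Psi(\xi_1,\dots,\xi_L)\big]\prod_{i=1}^b\Big(\int_{I_i}\frac\kappa2\,r\dd r\Big)^{j_i}.
\]
Thus, under $\QQ$, the process $\Pi_k$ converges to the stated Poisson process, independently of the $W_l$.

Since $D^{(L)}$ depends only on $W$, Proposition~\ref{prop:zeros} gives the same conclusion under $\MM_k^X$. By (P1) and \eqref{eq:uW}, the convergence is joint with that of $\sqrt k\,\varphi_\eta$, and the limits are independent.

\medskip
\paragraph{\it From close pairs to saddle connections.}
By Lemmas~\ref{lem:unif} and \ref{lem:surgery}, with probability $1-o(1)$,
\begin{equation}\label{eq:dist}
|d_\eta(x,y)-d(x,y)|\le k^{-1/4}d(x,y)+Cn^{-10}\qquad\text{for all }x,y\in X .
\end{equation}
So we may replace $d$ by $d_\eta$ in $\Pi_k$.

Fix $r>0$. With probability $1-o(1)$, no marked point has another singular point within hyperbolic distance $4r/k$, and no zero has two. Indeed, the complementary event has $\QQ$-probability $O(nk^{-2}+n^3k^{-4})$. Consider a saddle connection of length at most $r/k$ which starts at $x$. By \eqref{eq:dist}, it stays in the hyperbolic ball of radius $2r/k$ around $x$, which is a topological disc.

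Suppose that $x$ is a marked point. Then the saddle connection is a loop. The shortest such loop is simple and bounds a flat disc with a single corner, which contradicts the Gauss--Bonnet theorem.

So $x$ is a zero, and all cone angles in the disc exceed $2\pi$. The Gauss--Bonnet theorem now excludes geodesic monogons and bigons in the disc. Hence the saddle connection joins two distinct zeros, and it is the only one of length at most $r/k$ between them. Conversely, if two zeros satisfy $d_\eta\le r/k$, the shortest flat path between them meets no third singular point and is a saddle connection.

The saddle connections of length at most $r/k$ therefore correspond bijectively to the pairs with $d_\eta(z_i,z_j)\le r/k$, and their lengths are these distances. As $r$ is arbitrary, the theorem follows.\qed

\end{document}
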